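\documentclass[a4paper,oneside,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\DeclareMathOperator{\df}{def}

\begin{document}
\title{The least number of cycle lengths\\ in a regular Hamiltonian graph}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In 1999, M.\ Jacobson and J.\ Lehel asked how few distinct cycle lengths a $k$-regular Hamiltonian graph on $n$ vertices can have. They gave an example with about $\frac{k-2}{2k}n$ lengths, while the best published lower bound is $n^{1-o(1)}$. We prove that their example is asymptotically optimal for every $k\geq 3$. In particular, the minimum for cubic graphs is $n/6+o(n)$. The proof adapts the outlets used by Hil\'ario, de Lima, Nolin and Sidoravicius to embed binary sequences into percolation: a length is first reached approximately, and then corrected by detours reserved in advance.
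\end{abstract}

\section{Introduction}

\noindent{\bf 1.1. Statement of the result.}
All graphs are finite and simple. Write $\sigma(G)$ for the number of distinct lengths of cycles in $G$. For $3\leq k<n$ with $nk$ even, put
\[
f(n,k):=\min\{\sigma(G): G\text{ is Hamiltonian, $k$-regular, and has $n$ vertices}\},
\qquad \alpha_k:=\frac{k-2}{2k}.
\]
Jacobson and Lehel asked for the value of $f(n,k)$ in 1999 (see \cite{BGS,MPRRW}). They observed that a ring of copies of $K_{k,k}$ has only about $\alpha_kn$ cycle lengths, and conjectured that $f(n,k)$ grows linearly in $n$. The strongest published lower bound is due to Buci\'c, Gishboliner and Sudakov.

\begin{theorem}[\cite{BGS}]\label{thm:BGS}
A Hamiltonian graph with $n$ vertices and minimum degree at least $3$ has $n^{1-o(1)}$ distinct cycle lengths.
\end{theorem}

We answer the question of Jacobson and Lehel asymptotically, with the exact constant for each degree.

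\begin{theorem}\label{thm:main}
For every fixed $k\geq3$,
\begin{equation}\label{eq:main}
f(n,k)=\frac{k-2}{2k}\,n+O_k\big(n^{1-1/10000}\big).
\end{equation}
Moreover, for each $\varepsilon>0$ there is $n_0$ such that $f(n,k)\geq(\alpha_k-\varepsilon)n$ for all $n\geq n_0$ and all $k\geq3$.
\end{theorem}

\noindent\emph{Remark 1.} The upper bound is elementary. Let $n\geq2k$ be even and $q=\lfloor n/2k\rfloor$. Following Jacobson and Lehel, take $q-1$ copies of $K_{k,k}$, and one $k$-regular bipartite Hamiltonian graph on the remaining vertices. Delete an edge of a Hamilton cycle from each, and join the ends of the deleted edges so as to form a ring. The result is regular, Hamiltonian and bipartite. A cycle either lies in one piece, or visits at least four vertices of every piece. Hence
\begin{equation}\label{eq:upper}
f(n,k)\leq\alpha_kn+O(k).
\end{equation}

If $n>4k$ is odd, then $k$ is even and we modify the pieces. In each $K_{k,k}$, split one vertex into two terminals of degree $k/2$. In the last piece, delete a matching of $k/2$ edges, exactly one of which is on the Hamilton cycle. Add two terminals, and join each to the ends of this matching in one colour class. Now form a ring by identifying consecutive terminals. Every cycle going around the ring is odd and has length at least $2n/k-O(1)$, so \eqref{eq:upper} holds again.

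\medskip
\noindent\emph{Remark 2.} Theorem \ref{thm:main} and Remark 1 give $f(n,k)=\alpha_kn+o(n)$ whenever $k=o(n)$. For even $n$ this holds uniformly over $3\leq k\leq n/2$, because a bipartite graph has at most $n/2=\alpha_kn+n/k$ cycle lengths. For $k>n/2$, all lengths from $3$ to $n$ occur, by Bondy's theorem \cite{Bondy}.

\bigskip
\noindent{\bf 1.2. Comments and conjectures.}
Before Theorem \ref{thm:BGS}, the known lower bound for fixed $k$ was of order $\sqrt n$. It is attributed in \cite{BGS} to Gould, Jacobson and Pfender, and it also follows from \cite{MPRRW}. The recent paper \cite{WYYZ} still quotes the bound $n^{1-o(1)}$. For graphs whose minimum degree is linear in $n$, precise results were obtained by Gould, Haxell and Scott \cite{GHS}.

Our starting point is the work of Hil\'ario, de Lima, Nolin and Sidoravicius \cite{HLNS} on percolation of words. To read a run of prescribed length, they follow a path through a chain of \emph{outlets} until the length is right up to an error of about $\ell$. Each outlet offers a detour adding two vertices, and about $\ell$ outlets remove the error. We use the same scheme. A small part of the Hamilton cycle is reserved for outlets, and the rest is shortened by steps which the outlets can bridge. This produces every second length until only about $2n/k$ vertices remain, which accounts for the constant $\alpha_k=\frac12(1-\frac2k)$.

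Two things have to be added. First, the outlets of \cite{HLNS} are supplied by randomness, whereas our graph is arbitrary and may have no short cycles. We find structures in which the number $2$ is only a signed sum of path lengths, and we cancel the unwanted terms against other such structures. Second, outlets need not exist. Consider a long chain of $4$-cycles, each joined to the previous one through two opposite vertices and to the next one through the other two. Its cycles have length $4$ or length congruent to $2$ modulo $4$. We show that where outlets are missing, the chords cross so little that enough lengths can be counted directly.

Several other ingredients have precedents. Detours of size two are the \emph{adjusters} of Liu and Montgomery \cite{LM}, and cycles whose lengths differ by one or two go back to Bondy and Vince \cite{BV}. Filling the gaps of a sparse set of lengths with a dense one, and rerouting the Hamilton cycle through two chords, are central to \cite{BGS}; see also \cite{GKN}. The three paths in the proof of Lemma \ref{lem:path}(a) come from the classical method of vines \cite{BL}.

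\medskip
\noindent{\bf Conjecture and open problems.} Verstra\"ete \cite{V} proposed to study the problem under a minimum degree assumption. We conjecture that, for fixed $k\geq 3$, every Hamiltonian graph of minimum degree $k$ has at least $(\alpha_k-o(1))n$ cycle lengths. Our proof uses the upper bound on the degrees, and does not give this.

\medskip
\noindent\emph{Open problem 1.} Is $f(n,k)=\alpha_kn+O_k(1)$?

\medskip
\noindent\emph{Open problem 2.} Describe the cubic Hamiltonian graphs with $n/6+o(n)$ cycle lengths.

\section{Proof of Theorem \ref{thm:main}}

\subsection{Preliminaries}

Fix $k\geq3$ and write $\alpha=\alpha_k$. Let $G$ be a graph with $n$ vertices and maximum degree at most $k$. The positive constants $c,C$, and those implicit in $O(\cdot)$, depend only on $k$. We assume that $n$ is large, and put
\[
\delta:=n^{-1/10000},\qquad R:=\{0,2,4,\dots,2\lfloor n^{2/3}\rfloor\}.
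\]
A set of integers is \emph{rich} if it contains a translate of $R$.

The \emph{size} $|P|$ of a path or cycle $P$ is its number of vertices, and $G[P]$ is the subgraph that they induce. A \emph{chord} of $P$ is an edge of $G[P]$ which is not in $P$. Two chords \emph{cross} if their four ends are distinct and alternate along $P$. This defines the \emph{crossing graph} of a set of chords. The \emph{span} of a chord of a path is the subpath between its ends. We set
\[
\df(P):=\sum_{v\in P}\big(k-\deg_{G[P]}v\big),
\]
so that $P$ has at least $\frac12(k-2)|P|-\frac12\df(P)$ chords.

A \emph{route} of a path $P$ is a path in $G[P]$ with the same ends, and $\Lambda(P)$ is the set of sizes of the routes. We will define routes for some other structures too. Several structures are \emph{in series} within a larger one if their routes can be chosen independently and combined into a route of the larger one. Its set of sizes then contains a translate of the sum of theirs.

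We will change paths and cycles in two ways.

\medskip
\noindent\emph{Bypassing.} Let $e_1,\dots,e_r$ be pairwise non-crossing chords of a path $P$, listed by nondecreasing size of span. Put $Q_0=P$, and obtain $Q_j$ from $Q_{j-1}$ by replacing the subpath between the ends of $e_j$ with $e_j$. The sizes decrease strictly. Thus $r$ non-crossing chords give $r$ route sizes smaller than $|P|$.

Suppose also that the $e_j$ are vertex-disjoint. Let $F_j$ be the set of vertices of $P$ removed at step $j$, and $F_*$ the set of those which remain at the end. These sets are the \emph{parts}. The chords form a forest under inclusion of spans. The \emph{border} of $F_j$ consists of $e_j$ and its children, and the border of $F_*$ consists of the roots. A chord disjoint from all the $e_j$, with exactly one end in a part, crosses a member of its border. If the forest has at most $\lambda$ leaves, then
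\begin{equation}\label{eq:border}
\text{the borders of any $t$ parts have at most $2t+2\lambda$ members in total.}
\end{equation}

\noindent\emph{Switching.} Let $X,Y$ be disjoint subpaths with ends $x,x'$ and $y,y'$, and let $xy$, $x'y'$ be two further, disjoint edges. To \emph{switch} these edges, add them and delete the edges and interior vertices of $X$ and $Y$. Suppose that $X,Y$ lie on one path or cycle. If the two chords cross, the result is again one path with the same ends, or one cycle. If they do not cross, a cycle splits off. If instead $X$ lies on a cycle and $Y$ on a disjoint path or cycle, the switch merges the two.

\begin{definition}
Let $\Lambda$ be a finite nonempty set of integers. A \emph{value} of $\Lambda$ is an even integer of the form $d+d'+d''$, with $d,d',d''\in\Lambda-\Lambda$. For $K,T\geq1$, the set $\Lambda$ is \emph{$(K,T)$-full} if it has a value in $[t/K,Kt]$ for every real $t\in[1,T]$.
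\end{definition}

We apply these terms, and the term rich, to any structure through its set of route sizes. If $v_i$ is a value of $\Lambda_i$, then $\sum v_i$ is a value of $\sum\Lambda_i$. A $(K,T)$-full set is $(aK,aT)$-full for every $a\geq1$.

\begin{lemma}\label{lem:series}
If each $\Lambda_i$ is $(K,T_i)$-full, then $\sum\Lambda_i$ is $(2K,\sum T_i)$-full.
\end{lemma}

\begin{proof}
Let $1\leq t\leq\sum T_i$. If $t\leq T_i$ for some $i$, use $\Lambda_i$ alone. Otherwise some of the $T_i$ add up to a number in $[t,2t]$, and we add the corresponding values.
\end{proof}

We will use the Erd\H os--Szekeres theorem \cite{ES}: a sequence of $(r-1)^2+1$ distinct numbers has a monotone subsequence of length $r$. We also need the following decomposition.

\begin{lemma}\label{lem:intervals}
Let $y_1,\dots,y_N$ be distinct numbers. Then $\{1,\dots,N\}$ can be partitioned into consecutive nonempty intervals $B_1,B_2,\dots$ such that:
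\begin{itemize}
\item[(i)] $y_i<y_l$ whenever $i\in B_j$, $l\in B_{j'}$ and $j'\geq j+2$;
\item[(ii)] for each $j$ there is $i\in B_{j-1}\cup\{\min B_j\}$ with $y_i\geq y_{\max B_j}$ (for $j=1$, this means $i=1$).
\end{itemize}
\end{lemma}

\begin{proof}
Put $b_0=0$. While $b_{j-1}<N$, let $h_j=\max\{y_i:i\leq b_{j-1}+1\}$, let $b_j$ be the last index $l$ with $y_l\leq h_j$, and let $B_j=\{b_{j-1}+1,\dots,b_j\}$. The terms in $B_j$ are at most $h_{j+1}$, and those after $B_{j+1}$ exceed $h_{j+1}$. This gives (i). For $j\geq2$ we have $h_j\geq y_{b_{j-1}+1}>h_{j-1}$, so the index attaining $h_j$ exceeds $b_{j-2}+1$. This gives (ii).
\end{proof}

\subsection{Construction of outlets}

An \emph{outlet of size $d$} is a pair of routes whose sizes differ by $d$. A value need not be the size of an outlet. The next lemma turns values into outlets, using a few structures in series.

\begin{lemma}\label{lem:outlets}
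Let $K\geq2$ and $p=\lfloor K^2\log^4n\rfloor$. There is a list of targets $J_1,\dots,J_p$, each equal to $\{2\}$ or to an interval $[t/K,Kt]$ with $1\leq t\leq n^{2/3}$, with the following property. If $\Lambda_i\subset\{0,\dots,n\}$ has a value in $J_i$ for every $i$, then $\Lambda_1+\dots+\Lambda_p$ is rich.
\end{lemma}

\begin{proof}
Let $q=\lceil2\log_2n\rceil$. Suppose that $T_1,\dots,T_q$ are symmetric sets of integers containing $0$, and that $d_i,d_i'\in T_i$ with $|d_i|\leq2n$. Two subsets of the indices have the same sum of the $d_i$. So for some $j$ we can write $d_j=\sum_{i\neq j}\epsilon_id_i$ with $\epsilon_i\in\{-1,0,1\}$, and therefore
\begin{equation}\label{eq:cancel}
d_j+d_j'\in T_1+\dots+T_q.
\end{equation}

Now take $q^2$ sets $\Lambda_i$, with values $d_i+d_i'+d_i''$ in a common target $J$, and divide them into $q$ groups of $q$. By \eqref{eq:cancel}, the difference set of the sum of each group contains $d_j+d'_j$ for some $j$ in the group. It also contains $d''_j$. Applying \eqref{eq:cancel} to these $q$ difference sets shows that the sum of all $q^2$ sets has two elements whose difference is one of the given values. We have obtained an outlet of even size in $J$.

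Make $\lceil K\rceil$ outlets of size $2$. Then, for each $j\geq0$ with $t_j:=(1+K^{-2})^j\leq n^{2/3}$, make an outlet of even size in $[t_j/K,Kt_j]$. This takes $O(K^2\log^3n)$ sets, and we pad the list to length $p$. Suppose that the subset sums of the sizes preceding the $j$th outlet include $0,2,\dots,A$ with $A\geq Kt_j$, as they do for $j=0$. That outlet extends the progression to at least $A+t_j/K\geq Kt_{j+1}$. The final progression contains $R$.
\end{proof}

We now look for values in three kinds of structures: paths, combs and ladders.

\begin{lemma}\label{lem:path}
Let $P$ be a path with $N\geq1$ chords, drawn from left to right.
\begin{itemize}
\item[(a)] $\Lambda(P)$ is $(C|P|/N,N)$-full.
\item[(b)] Suppose that $2$ is not a value of $\Lambda(P)$. Then the chords crossing a given chord from the right all have the same right end, and those crossing it from the left all have the same left end. Moreover, the crossing graph is bipartite.
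\end{itemize}
\end{lemma}

\begin{proof}
Identify the vertices of $P$ with consecutive integers.

(a) Choose $m\geq N/k$ chords $e_1,\dots,e_m$ with left ends $z_1>\dots>z_m$. Let $u_j$ be the number of edges covered by the spans of $e_1,\dots,e_j$. Let $r_j$ be the least number of these chords needed to cover the same edges, and put $g_j=u_j-r_j$, with $g_0=0$.

List the chords $x_iy_i$ of a smallest cover from left to right. Both $x_i$ and $y_i$ increase strictly, and $y_i<x_{i+2}$. Consider three routes. The first bypasses along the odd-numbered chords, and the second along the even-numbered ones. The third uses all the chords in order, moving along $P$ from $y_i$ to $x_{i+1}$ in whichever direction is needed. Together they use each uncovered edge three times, each covered edge once, and each chord twice. So their sizes add up to $3|P|-2g_j$.

Each $e_j$ covers the new edge $\{z_j,z_j+1\}$. Hence $g_j\geq g_{j-1}$, strictly if $e_j$ covers two new edges. In particular $g_1>0$. If $e_{j+1}$ and $e_{j+2}$ each cover only one new edge, then $z_{j+2}=z_{j+1}-1$ and $e_{j+2}$ covers both of these edges, so $r_{j+2}\leq r_j+1$. In all cases $g_{j+2}>g_j$.

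Thus $\Lambda(P)+\Lambda(P)+\Lambda(P)$ contains $h+1$ numbers of equal parity in $[0,3|P|]$, where $h\geq N/2k$. For each integer $u\in[1,h]$, two of them which are $u$ places apart differ by a number in $[u,6|P|u/h]$. This difference is a value. Given $t\in[1,N]$, take $u=\lceil th/N\rceil$.

(b) Suppose that $e=uv$ is crossed by $f=xy$ and $g=x'y'$, where $u<x,x'<v<y<y'$. Let $P_e,P_f,P_g$ be the routes which bypass along one chord. Let $Z_f$ be the route which uses $e$, goes back to $x$ and uses $f$, and define $Z_g$ in the same way. Let $A$ be the route which uses $e$, goes on to $y$, follows $f$ to $x$, goes to $x'$ and uses $g$. Then
\[
|A|+|P_f|-|P_e|-|P_g|=2\ \text{ if }x\leq x',\qquad
|A|+|Z_f|-|P_e|-|Z_g|=2\ \text{ if }x>x'.
\]
This and its mirror image prove the first assertion.

Write $e\to f$ if $f$ crosses $e$ from the right. Suppose that $e\to f$, $e\to g$ and $f\to h$, with $f\neq g$. Then $f$ and $g$ have a common right end, and the right end of $h$ lies beyond it. So $h$ does not cross $e$, and it starts at or after the right end of $e$. Hence $g\to h$, which is impossible because $f$ and $g$ have different left ends.

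The orientation is acyclic, so any cycle of the crossing graph splits into directed paths leaving its sources. By the previous paragraph, each of these paths has one edge. The cycle is therefore even.
\end{proof}

\begin{definition}
A \emph{comb} consists of two disjoint paths $X,Y$ and a set of vertex-disjoint edges between them, called \emph{rungs}. The path $X$ is its \emph{back}. A route of the comb is a path in it which joins the ends of $X$.

A \emph{ladder} consists of the same data, with $X$ and $Y$ oriented. A route of the ladder is a pair of disjoint paths in it which link the two initial vertices to the two final vertices, in either pairing. Its size is its total number of vertices.
\end{definition}

In both cases we number the rungs along $X$, and write $x_i,y_i$ for the positions of the ends of rung $i$ along $X$ and $Y$.

\begin{lemma}\label{lem:comb}
A comb with $N\geq5$ rungs has the value $2$, has a value in $[cN,2|X|]$, and is $(C|X|/N,N)$-full.
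\end{lemma}

\begin{proof}
For $i<l$, the route which leaves $X$ by rung $i$ and returns by rung $l$ has size $|X|+e_{il}$, where
\[
e_{il}=2+|y_i-y_l|-(x_l-x_i).
\]
For $o<i<l$ we obtain the values
\begin{align}
e_{oi}+e_{il}-e_{ol}&=2 &&\text{if $y_o,y_i,y_l$ is monotone},\label{eq:two}\\
e_{oi}-e_{il}-e_{ol}&=2(x_l-x_i)-2 &&\text{if }y_o<y_l<y_i.\label{eq:inversion}
\end{align}
Any five rungs contain a monotone triple, so $2$ is a value.

Relabel the first rung as $0$. After orienting $Y$ suitably, we can keep $N'\geq(N-1)/2$ other rungs, all with $y_i>y_0$. Apply Lemma \ref{lem:intervals} to them. Put $B_0=\{0\}$, $B_j=\emptyset$ for $j<0$, and $W_j=B_{j-4}\cup\dots\cup B_j$. Regard $W_j$ as a comb on the shortest subpaths of $X$ and $Y$ containing its ends.

If $|B_j|\geq3$, use \eqref{eq:inversion} with $l=\max B_j$, with $i$ from Lemma \ref{lem:intervals}(ii), and with $o\in B_{\max(j-3,0)}$. If $|B_j|\leq2$ and $j\geq5$, use \eqref{eq:two} with one rung from each of $B_{j-4},B_{j-2},B_j$. In both cases $W_j$ has a value which is at least $2|B_j|/3$ and at most twice the size of its back.

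The combs $W_j$ with $j$ in one residue class modulo $6$ are disjoint, hence in series. For some class, their values add up to a number in $[(N'-8)/9,2|X|]$. This proves the second assertion, the value $2$ being enough for bounded $N$.

Finally, given $t\in[1,N]$, put $u=\max(5,\lfloor t\rfloor)$. Some $u$ consecutive rungs lie on a subpath of $X$ of size at most $2u|X|/N$. Apply the second assertion to them.
\end{proof}

Two rungs $i<l$ of a ladder \emph{cross} if $y_i>y_l$. They then define a route, their \emph{twist}. One of its paths passes from $X$ to $Y$ by rung $i$, and the other passes from $Y$ to $X$ by rung $l$. The size of the twist is $|X|+|Y|-s_{il}$, where $s_{il}=(x_l-x_i)+(y_i-y_l)-2$.

\begin{lemma}\label{lem:ladder}
Suppose that a ladder has $N\geq1$ disjoint triples of pairwise crossing rungs, and put $\ell=|X|+|Y|$. Then it has the value $2$ and is $(C\ell/N,N)$-full.
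\end{lemma}

\begin{proof}
A triple $o<i<l$ gives $s_{ol}-s_{oi}-s_{il}=2$.

Keep only the $3N$ rungs of the triples, and apply Lemma \ref{lem:intervals}. Let $W_j$ be the smallest subladder with rungs $B_{j-1}\cup B_j\cup B_{j+1}$, and let $\ell_j$ be its number of vertices. We claim that $W_j$ is $(C\ell_j/|B_j|,|B_j|)$-full.

Any triple meeting $B_j$ lies in $W_j$, and gives the value $2s_{ol}\in[4,2\ell_j]$. This proves the claim when $|B_j|\leq100$.

Otherwise, take $l=\max B_j$ and $i$ from Lemma \ref{lem:intervals}(ii). Every other rung of $B_j$ crosses $i$ or $l$. Reversing both paths if necessary, we may assume that at least $(|B_j|-2)/2$ rungs $g>i$ of $B_j$ satisfy $y_g<y_i$. Let $r$ be the first of them. In the twist of $i$ and $r$ in $W_j$, let $Q$ be the path which uses $r$. Each other such rung $g$ has its $X$-end on $Q$. If $y_g<y_r$, then $g$ is a chord of $Q$. If $y_g>y_r$, then $g$ joins $Q$ to the unused subpath of $Y$ strictly between $y_r$ and $y_i$. One of these cases covers at least $|B_j|/5$ rungs. The claim follows from Lemma \ref{lem:path}(a) or Lemma \ref{lem:comb}, with the other path of the twist kept fixed.

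The $W_j$ with $j$ in one residue class modulo $4$ are disjoint and occur in the same order on $X$ and $Y$, so they are in series. For some class, $\sum|B_j|\geq3N/4$. The indices with $\ell_j>4\ell|B_j|/N$ contribute at most $N/4$ to this sum. Apply Lemma \ref{lem:series} to the others.
\end{proof}

A large comb contains all the outlets that we need.

\begin{lemma}\label{lem:bigcomb}
A comb in $G$ with $N\geq\delta^{100}n=n^{0.99}$ rungs is rich.
\end{lemma}

\begin{proof}
Take $K=n^{0.011}$ in Lemma \ref{lem:outlets}, so that $p\leq n^{0.03}$. Cut each of $X$ and $Y$ into $M=\lceil n^{0.05}\rceil$ subpaths, each meeting at most $2N/M$ rungs. We treat the targets one at a time. Each will use one new subpath of $X$ and at most two new subpaths of $Y$, so the resulting structures are in series. At every stage, at least $N/2$ rungs are \emph{free}, meaning that both their ends lie in unused subpaths.

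For the target $\{2\}$, find two unused subpaths joined by five rungs, and apply Lemma \ref{lem:comb}.

For the target $[t/K,Kt]$, put $u=\lceil t\rceil+4$. Within each unused subpath $I$ of $X$, divide the free rungs into consecutive groups of $3u$, leaving fewer than $3u$ over. Discard a group if it contains the first or the last rung from $I$ to some subpath of $Y$. At least $N/6u-M-2M^2\geq N/7u$ groups remain. One of them therefore lies on a subpath of size at most $7un/N=O(tn^{0.01})$.

If the first $u$ and the last $u$ rungs of this group all end in one subpath of $Y$, then Lemma \ref{lem:comb} gives a value in the target. Otherwise there are a rung $i$ among the first $u$, and a rung $l$ among the last $u$, which end in different subpaths $J$ and $J'$. Since the group was not discarded, there are a rung $l'<i$ from $I$ to $J'$ and a rung $i'>l$ from $I$ to $J$.

Let $Q_1$ be the path between the ends of $I$ which makes the excursion from $l'$ to $l$ through $J'$. Let $Q_2$ make the excursion from $i$ to $i'$ through $J$. Let $Q_3$ make both, going back from $x_l$ to $x_i$ in between. Then
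\[
|I|+|Q_3|-|Q_1|-|Q_2|=2(x_l-x_i)\in[t/K,Kt].
\]
Lemma \ref{lem:outlets} now applies.
\end{proof}

\subsection{Block argument}

We will find outlets or count lengths in one block of the Hamilton cycle at a time. The next lemma deals with a single block.

\begin{lemma}\label{lem:block}
Let $P$ be a path of size $m\geq\delta^{12}n$. If $\Lambda(P)$ is not rich, then
\[
|\Lambda(P)|\geq\alpha m-O(\df(P)+\delta m).
\]
\end{lemma}

\begin{proof}
Put $\kappa=\lceil\delta^{90}n\rceil$. Every chord is crossed by fewer than $\kappa$ chords. Otherwise, the route which bypasses along it and the interior of its span would form a comb with at least $\kappa/2k$ rungs, contrary to Lemma \ref{lem:bigcomb}.

\medskip
\noindent\emph{Step 1: windows and cells.} Cut $P$ into $M=\lceil\delta^{-10}\rceil$ disjoint subpaths of nearly equal size, called \emph{windows}. A chord is \emph{inner} if its ends lie in one window, and is a \emph{rung} otherwise. The rungs between two given windows form a \emph{cell}. For each cell and each of its two windows, order the rungs by their ends in that window, and discard the first $2\kappa$ and the last $2\kappa$. This discards $O(\kappa M^2)=O(\delta m)$ chords.

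Surviving rungs $f,g$ from different cells do not cross. Indeed, suppose that they do. If the four windows are distinct, then $f$ crosses the whole cell of $g$. If the cells share a window, then $f$ crosses the $2\kappa$ discarded rungs lying beyond $g$ in that window. Both are impossible. In particular, the cells with survivors form an outerplanar graph on the windows, so there are at most $2M$ of them.

When $k=3$, chords are vertex-disjoint, and we also have:
\begin{equation}\label{eq:onecell}
\text{the surviving rungs which cross an inner chord $e$ all belong to one cell.}
\end{equation}
Indeed, suppose that $f,g$ from different cells end in the span of $e$, with $f$ to the left of $g$. The cell of $f$ has $2\kappa$ discarded rungs to the right of $f$ in this window. Fewer than $\kappa$ of them end in the span of $e$. The others end to the right of $g$. Since $f$ does not cross $g$, they all do, which is impossible.

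\medskip
\noindent\emph{Step 2: looking for outlets.} A \emph{site} is a window, or a cell with survivors. The routes of a window are its routes as a path. For a cell with windows $I$ before $J$, orient $I$ forwards and $J$ backwards. Its routes are the pairs of disjoint paths in $G[I\cup J]$ linking the two initial vertices to the two final ones. With this orientation, two rungs cross in the ladder sense exactly when they cross as chords.

Sites with no common window are in series within $P$. To see this, insert their routes starting from the innermost sites. Each route of a cell keeps the subpath between its two windows, possibly reversing it.

Call a site \emph{exact} if it has the value $2$, and \emph{wide} if it is $(\delta^{-2},n^{2/3})$-full. Take $K=\delta^{-2}$ in Lemma \ref{lem:outlets}, so that $p\leq\delta^{-5}$. Since $P$ is not rich, we cannot choose $p$ exact sites and $p$ wide sites with no common windows. A greedy attempt therefore yields at most $4p$ windows which meet all exact sites, or meet all wide sites. Discard the $O(\delta m)$ chords with an end in these windows.

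Suppose that they meet all wide sites. By Lemma \ref{lem:path}(a), each remaining window has fewer than $\delta m/M$ inner chords, and we discard these. By Lemma \ref{lem:ladder}, each remaining cell has fewer than $\delta m/M$ vertex-disjoint triples of pairwise crossing rungs. Discarding $O(\delta m)$ more rungs destroys all such triples. Within a cell, crossing from the right is a partial order, and it now has no chain of three elements. So the crossing graph of the survivors is bipartite. Half of them are pairwise non-crossing, and bypassing proves the lemma.

We may thus assume that no remaining site is exact. From now on we consider only surviving chords. By Lemma \ref{lem:path}(b), the inner chords have a bipartite crossing graph. By Lemma \ref{lem:ladder} and the argument just given, so do the rungs. Hence a quarter of the chords are pairwise non-crossing. Since $(k-2)/8\geq\alpha$ for $k\geq4$, only the cubic case remains.

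\medskip
\noindent\emph{Step 3: the case $k=3$.} Write $\eta=\df(P)+\delta m$. All but $O(\eta)$ vertices are ends of surviving chords. An inner chord $e$ is crossed by at most two inner chords, by Lemma \ref{lem:path}(b). It is crossed by at most four rungs. Otherwise, by \eqref{eq:onecell}, five rungs join the interior of its span to a single other window. After bypassing along $e$ they form a comb, and Lemma \ref{lem:comb} makes their cell exact.

Choose a maximal non-crossing family of rungs $e_1,\dots,e_r$, and bypass to obtain $Q_0,\dots,Q_r$. Call an inner chord \emph{short} if its span has at most six interior vertices. Call $Q_j$ \emph{supplied} if it contains at least $\delta m$ disjoint spans of short chords. Stop at the first $s$ for which $Q_s$ is not supplied, or at $s=r$ if there is none. Let $F_1,\dots,F_s,F_*$ be the parts defined by $e_1,\dots,e_s$. We credit $F_j$ with the route sizes in $(|Q_j|,|Q_{j-1}|]$, and $F_*$ with those at most $|Q_s|$.

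Suppose that $|F_j|\leq\delta m$. The short chords of $Q_{j-1}$ let us descend from $|Q_{j-1}|$ by steps of at most six, over a distance of at least $\delta m$. So $F_j$ is credited with at least $|F_j|/6$ sizes.

Call the other parts, including $F_*$, \emph{large}. There are at most $1+1/\delta$ of them. The forest has at most $M$ leaves, since each rung spans an edge between two windows. By \eqref{eq:border}, the borders of the large parts have $O(M)$ members, and these are crossed by $O(\kappa M)=O(\delta m)$ chords. For a large part $F$, let $E(F)$ be the set of chords other than $e_1,\dots,e_s$ with both ends in $F$. It follows that all but $O(\eta)$ vertices of the large parts are covered by the sets $E(F)$.

If $F\neq F_*$, or if $s=r$, then by maximality $E(F)$ contains only inner chords. So its crossing graph is bipartite.

In the remaining case, $F=F_*$ and $Q_s$ is not supplied. Consider the inner chords of $E(F_*)$, ordered by inclusion of spans. Their spans lie in $Q_s$. No three of them cross pairwise, so a vertex lies in the spans of at most two minimal ones, and of at most two maximal ones. A minimal one is short unless its span contains a vertex not covered by $E(F_*)$, because at most six chords cross it. At least half of the short minimal ones have pairwise disjoint spans, so there are fewer than $2\delta m$ of them. Hence there are $O(\eta)$ minimal chords, and $O(\eta)$ maximal ones. Remove from $E(F_*)$ the $O(\eta)$ rungs which cross a maximal one. No rung now crosses an inner chord, and the crossing graph is again bipartite.

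In each large part, bypass along a non-crossing half of $E(F)$. This credits the large parts with at least $\frac14\sum|F|-O(\eta)$ sizes in total. Adding the other parts gives $|\Lambda(P)|\geq m/6-O(\eta)$.
\end{proof}

To apply Lemma \ref{lem:block}, we need blocks which few edges leave.

\begin{lemma}\label{lem:peel}
Let $D$ be a cycle with $|D|\geq10\delta n$. Then $G[D]$ contains a cycle $D'$ with one of the following properties.
\begin{itemize}
\item[(A)] We have $|D'|\geq|D|-\delta n$, and $G[D]$ contains a comb $(X,Y)$ with at least $\delta^{100}n$ rungs, where $X$ is a subpath of $D'$ with $|X|\leq\delta n$, and $Y$ is disjoint from $D'$.
\item[(B)] Some subpath $U$ of $D'$ has its ends adjacent in $G$, and can be cut into disjoint subpaths, called blocks, of sizes between $\delta^{12}n$ and $2\delta n$. Moreover $|D|-|D'|=O(\delta|U|)$, and in total $O(\delta|U|)$ edges of $G[D]$ join a block to a vertex outside that block.
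\end{itemize}
\end{lemma}

\begin{proof}
Put $w=\lceil\delta^2n\rceil$, and cut $D$ into windows of sizes between $w$ and $2w$. A pair of distinct, non-consecutive windows is \emph{heavy} if at least $\delta^5n$ chords join them, and \emph{light} otherwise. Among any $j$ windows, the light pairs carry at most $j^2\delta^5n=O(\delta jw)$ chords.

If no pair is heavy, let $D'=D$ and let $U$ be $D$ minus an edge. Cut $U$ into blocks of sizes between $\delta n/2$ and $2\delta n$. Each cut separates $O(w)$ edges between equal or consecutive windows, so (B) holds.

Otherwise, choose a heavy pair $I,J$ and an arc from $I$ to $J$ containing as few windows as possible. No other pair of windows in this arc is heavy. By the pigeonhole principle, there are disjoint chords $f,f'$ from $I$ to $J$ whose ends bound subpaths $X_0\subset I$ and $Y_0\subset J$ of size at most $n^{0.6}$.

Suppose that at most $\delta^3n$ chords cross $f$. Let $D'=D$, and let $U$ be the portion of the chosen arc between the ends of $f$. Then $|U|\geq w$, and $O(\delta|U|)$ edges leave $U$. If $|U|\leq2\delta n$, take $U$ as a single block. Otherwise cut it as before; the chords from $I$ to $J$ add only $O(w)$ to the count. Again (B) holds.

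Suppose finally that more than $\delta^3n$ chords cross $f$. At least half of them join the two arcs of $D-(X_0\cup Y_0)$. So there are subpaths $X_1,Y_1$, one in each arc and of size at most $w$, which are joined by $c\delta^7n$ chords. Among these, choose $c\delta^{-5}$ disjoint chords whose ends in $X_1$ are at least $\delta^{12}n$ apart. By the Erd\H os--Szekeres theorem, at least $\delta^{-2}$ of them form a sequence $g_1,g_2,\dots$ which is monotone on both $X_1$ and $Y_1$.

Let $a_i$ be the sum of the distances from $g_1$ to $g_i$ along $X_1$ and $Y_1$. Since $1\leq a_i\leq n$ for $i\geq2$, some $i\geq2$ satisfies $a_{i+1}\leq(1+\delta)a_i$. Switch $g_1$ and $g_{i+1}$. If two cycles result, then one contains $X_0$ and the other contains $Y_0$, and we merge them by switching $f$ and $f'$. In either case we obtain a cycle $D_0$ through $g_1$.

Let $U$ be the path which goes from one end of $g_1$ along $X_1$ to $g_i$, follows $g_i$, and returns along $Y_1$ to the other end of $g_1$. Then $\delta^{12}n\leq|U|\leq2w$, and the interior of $U$ is disjoint from $D_0$. Only $\delta a_i+O(n^{0.6})=O(\delta|U|)$ vertices of $D$ lie outside $D_0\cup U$.

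If at most $\delta^{13}n$ edges join the interior of $U$ to $D_0$, obtain $D'$ from $D_0$ by replacing $g_1$ with $U$. Then (B) holds with one block. Otherwise, at least $c\delta^{15}n$ disjoint edges join the interior of $U$ to some subpath of $D_0$ of size at most $w$. Then (A) holds with $D'=D_0$.
\end{proof}

\subsection{End of the proof}

It remains to use the outlets. The next lemma counts the lengths obtained when a path is placed in series with a rich structure.

\begin{lemma}\label{lem:shorten}
Every path $P$ satisfies $|\Lambda(P)+R|\geq\alpha|P|-O(\df(P)+n^{0.95})$.
\end{lemma}

\begin{proof}
We work in $G[P]$, and put $m=|P|$, $w=\lceil n^{0.55}\rceil$ and $W=\lceil n^{0.6}\rceil$. For a route $Q$, let $\tau(Q)$ be the number of vertices outside $Q$ which are adjacent to three consecutive vertices of $Q$. A \emph{move} replaces $Q$ by a route $Q'$ such that
\[
1\leq d:=|Q|-|Q'|\leq W\quad\text{and}\quad\tau(Q')\leq\tau(Q)+kd.
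\]
The set $\Lambda(P)+R$ then contains at least $d/2$ integers of $[|Q'|,|Q|)$. If $\tau(Q')>0$, it contains all $d$ of them, since $|Q'|+1\in\Lambda(P)$. In either case it contains at least $\frac12\big(d+(\tau(Q')-\tau(Q))/k\big)$ of them.

Start from $P$ and make moves until none is possible. Let $Q$ be the final route, and $\tau=\tau(Q)$. Summing over the moves, we obtain
\begin{equation}\label{eq:above}
\big|(\Lambda(P)+R)\cap[|Q|,m)\big|\geq\tfrac12\big(m-|Q|+\tau/k\big).
\end{equation}

A \emph{shortcut} is a chord of $Q$, or a path $xzy$ with $z\notin Q$ and with $x,y$ at distance at least three along $Q$. Each vertex lies on at most $k^2$ shortcuts. We can bypass and switch along vertex-disjoint shortcuts just as along chords.

Suppose that doing so with $j$ shortcuts reduces the size by $d$, where $j\leq d\leq W$. We claim that this is a move. A vertex newly counted by $\tau$ has either just been removed, or is adjacent to both ends of a new edge. The number of removed vertices is $d$ plus the number of two-edge shortcuts used. A new chord accounts for at most $k-1$ vertices of the second kind, and a two-edge shortcut for at most $k-2$. So $\tau$ increases by at most $d+j(k-1)\leq kd$, as claimed.

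In particular, the ends of every shortcut are more than $W$ apart. Cut $Q$ into windows of size $w$, the last one possibly smaller. Call a pair of windows, and the shortcuts joining them, \emph{heavy} if there are at least $C_0$ such shortcuts, where $C_0$ is a large constant. Only $O((n/w)^2)=O(n^{0.9})$ shortcuts are not heavy.

Two heavy shortcuts with ends in four distinct windows cannot cross. Otherwise, choose two shortcuts from each of the two heavy pairs, all four disjoint, so that the two ends in each window are at least ten apart. If the two shortcuts of one pair cross, switch them. If not, switch both pairs: the first switch splits off a cycle, and the second merges it back. Either way we have made a move.

Choose a maximal family $\mathcal F$ of vertex-disjoint heavy shortcuts, no two of which have ends in a common window. It is non-crossing and has $O(n/w)$ members. Bypass along them. The $j$th step reduces the size by some $d_j\geq\max(1,|F_j|-1)$. Call $F_*$ and the parts with $d_j>W$ \emph{large}, and let $S$ be their union. Each of the other steps contributes at least $d_j/2$ elements to $\Lambda(P)+R$, so
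\begin{equation}\label{eq:below}
\big|(\Lambda(P)+R)\cap[0,|Q|)\big|\geq\tfrac12\big(|Q|-|S|\big)-O(n/w).
\end{equation}

There are $O(n/W)$ large parts, and the forest has $O(n/W)$ leaves. By \eqref{eq:border}, the windows containing an end of a border member of a large part have $O(nw/W)=O(n^{0.95})$ vertices in total.

Suppose that a heavy shortcut $g$ avoids these windows, is disjoint from all members of $\mathcal F$, and has an end in a large part $F$. It crosses no member of the border of $F$, so its other end is also in $F$. Its two windows then lie in $F$ and contain no end of a member of $\mathcal F$. We could add $g$ to $\mathcal F$, a contradiction. Hence only $O(n^{0.95})$ shortcuts have an end in $S$.

Let $S'$ consist of the vertices of $S$ which are not ends of shortcuts, so that $|S'|\geq|S|-O(n^{0.95})$. At least $(k-2)|S'|-\df(P)$ edges join $S'$ to vertices outside $Q$. For each vertex outside $Q$, its neighbours in $S'$ are pairwise at distance at most two along $Q$. So it has at most three of them, and it has three only if it is counted by $\tau$. Therefore
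\[
(k-2)|S'|-\df(P)\leq2(m-|Q|)+\tau\leq2(m-|S'|)+\tau,
\]
which gives $|S|\leq(2m+\tau+\df(P))/k+O(n^{0.95})$. When we add \eqref{eq:above} and \eqref{eq:below}, the terms in $\tau$ cancel, and the lemma follows.
\end{proof}

We now show that there are constants $C_1,C_2$ such that every cycle $D$ of $G$ satisfies
\begin{equation}\label{eq:induction}
\sigma(G[D])\geq\alpha|D|-C_1\df(D)-C_2\,\delta\,(|D|+n).
\end{equation}
Take $C_1$ larger than the implicit constants in Lemmas \ref{lem:block} and \ref{lem:shorten}, and then take $C_2$ sufficiently large. We use induction on $|D|$. The inequality is trivial if $|D|\leq C_2\delta n$. Otherwise, apply Lemma \ref{lem:peel}.

Suppose that (A) holds, or that (B) holds and some block $X$ is rich. In case (A), the comb is rich by Lemma \ref{lem:bigcomb}. Let $P$ be the path $D'-X$. Then $|P|\geq|D|-O(\delta n)$ and $\df(P)\leq\df(D)+O(\delta n)$. Any route of $P$, together with any route of the comb or block, forms a cycle. So the cycle lengths of $G[D]$ contain a translate of $\Lambda(P)+R$, and Lemma \ref{lem:shorten} gives \eqref{eq:induction}.

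Suppose instead that (B) holds, with blocks $U_1,\dots,U_r$, none of them rich. Put $u=|U|$. The blocks are in series, and $|A+B|\geq|A|+|B|-1$ for finite nonempty sets of integers. Lemma \ref{lem:block} therefore gives
\[
|\Lambda(U)|-1\geq\alpha u-C_1\sum_i\df(U_i)-O(\delta u).
\]
If $U$ contains all the vertices of $D'$, we close its routes with the edge joining its ends, and \eqref{eq:induction} follows. Otherwise, let $D''$ be the cycle obtained from $D'$ by replacing $U$ with that edge. The routes of $U$ give $|\Lambda(U)|-1$ cycle lengths greater than $|D''|$, so
\[
\sigma(G[D])\geq\sigma(G[D''])+|\Lambda(U)|-1.
\]
By (B),
\[
\df(D'')+\sum_i\df(U_i)\leq\df(D)+O(\delta u),\qquad
|D|-u-O(\delta u)\leq|D''|\leq|D|-u+2.
\]
Apply the induction hypothesis to $D''$. The errors add up to $O(C_1\delta u)$, while the last term of \eqref{eq:induction} improves by at least $C_2\delta(u-2)$. This completes the induction.

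If $G$ is $k$-regular and $D$ is a Hamilton cycle, then $\df(D)=0$. So \eqref{eq:induction} gives $\sigma(G)\geq\alpha_kn-O(\delta n)$, which together with \eqref{eq:upper} proves \eqref{eq:main}.

For the uniform statement, fix $k_0\geq\max(3,3/\varepsilon)$, and let $G$ be $k$-regular and Hamiltonian with $k\geq k_0$. The chords of a Hamilton cycle form a $(k-2)$-regular graph, so by Vizing's theorem \cite{Vizing} they can be partitioned into $k-1$ matchings. Keep the cycle and the $k_0-2$ largest matchings. The resulting graph has maximum degree at most $k_0$, and with respect to $k_0$ its Hamilton cycle $D$ satisfies $\df(D)\leq k_0n/(k-1)$. Now \eqref{eq:induction} gives $\sigma(G)\geq(\frac12-\varepsilon)n$ as soon as $k$ and $n$ are large in terms of $\varepsilon$. The finitely many remaining values of $k$ are covered by \eqref{eq:main}, and Theorem \ref{thm:main} is proved. \qed

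\end{document}
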